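\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\bE}{{\bf E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Lyapunov spectrum of Euler schemes for 2D NS]{Convergence of the Lyapunov spectrum of a space-time Euler scheme for the stochastic 2D Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
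We discretize the 2D Navier-Stokes equations on the torus, with a non-degenerate additive noise, by a semi-implicit Euler scheme in time and a Fourier-Galerkin method in space. We prove that every Lyapunov exponent of the scheme converges to the corresponding exponent of the equation, faster than any power of the logarithm of the mesh. We also bound the $L^2(\Omega)$ error of the usual algorithm computing these exponents, for any initial condition and any length of the simulation. The viscosity and the strength of the noise are arbitrary. The main step is an estimate, independent of the mesh, which shows that the tangent spaces of the scheme cannot remain at high frequencies.
\end{abstract}
\maketitle

\section{Introduction}

Error estimates for stochastic fluid equations compare a numerical trajectory with the exact one on a fixed time interval. Their constants grow exponentially with the length of this interval. In a turbulent regime this growth is expected to be real, since the flow amplifies perturbations at the rate given by its top Lyapunov exponent. The Lyapunov exponents tell how long a simulation can be trusted, whether the flow is chaotic, and how many unstable directions it has. In practice they are themselves found by simulation, by running a scheme and its linearization for a very long time. This paper proves that the numbers obtained in this way are the right ones.

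We study the vorticity equation
\begin{equation}\label{NS}
dw+\big(-\nu\Delta w+u\cdot\nabla w\big)\,dt=f\,dt+dW,\qquad u=\nabla^\perp\Delta^{-1}w,
\end{equation}
on the torus $(\RR/2\pi\ZZ)^2$. Here $\nu>0$, $f$ is a smooth force, and $W$ is a Wiener process whose Fourier coefficients decay like a power.

On a fixed time interval, rates of convergence in probability were proved in \cite{CP,BD}. Bessaih and Millet \cite{BM1,BM2} obtained rates in $L^2(\Omega)$ for space-time Euler schemes, which range from logarithmic to polynomial according to the noise and the finite elements. Glatt-Holtz and Mondaini \cite{GM} proved that the invariant measures of the scheme used below converge to that of \eqref{NS}. These results do not give the convergence of the exponents. Indeed, sums of leading exponents are only upper semi-continuous in general, and they can drop under arbitrarily small perturbations \cite{Bo}. In infinite dimension there is a second obstacle: the tangent vectors could escape to the smallest resolved scales, where the scheme does not approximate the equation.

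For finite dimensional stochastic equations, the approximation of the top exponent goes back to Talay and Grorud \cite{Ta,GT}. In Hilbert spaces, stability of the exponents is known when an independent Gaussian noise is added to the linear operators themselves \cite{FGQ}. Bedrossian and Punshon-Smith \cite{BPS} proved that Galerkin truncations of \eqref{NS} are chaotic for small viscosity. The closest works deal with the exact equation, for non-degenerate noises. Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} proved that the top exponent is finite. Following \cite{HR}, they showed that the noise makes high frequency states unstable; they point out that their method excludes Galerkin truncations. Unique ergodicity of the projective process was then obtained in \cite{LLL,PSR}. To our knowledge, convergence of the exponents under discretization was open, even for the top exponent, without a rate, and without time discretization.

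Let $k$ be the time mesh and $N$ the frequency cut-off. We only require $N\le k^{-\gamma}$ for some fixed $\gamma$. Let $\lambda_m$ be the $m$-th exponent of \eqref{NS}, and $\widehat\lambda_m(T)$ the value returned by the algorithm of Benettin et al.\ \cite{BGGS} after time $T$. Our main result, Theorem \ref{main}, states that for every $m$ there is $\theta>0$ such that
\[
\EE\big|\widehat\lambda_m(T)-\lambda_m\big|^2\le C\Big[\frac1T+\exp\Big(-\Big|\ln\Big(k+\frac1N\Big)\Big|^\theta\Big)\Big],
\]
whatever the initial tangent vectors. Letting $T\to\infty$ shows that the whole Lyapunov spectrum of the scheme converges. In particular, the equation is chaotic if and only if its fine discretizations are uniformly chaotic.

The core of the proof is a bound on the frequency of the tangent spaces of the scheme. It holds in every dimension $m$, up to the cut-off, and uniformly in $(N,k)$. The mechanism is the instability found in \cite{HR,HPRY}, but the argument is different. A space which stays at high frequency during a short time forces a holomorphic function of the noise to be extremely small. An explicit variation of the noise shows that the gradient of this function is much larger, and a Gaussian vector is unlikely to have both properties. We combine this bound with a mixing estimate for the exact tangent flow. That part adapts methods of Furstenberg and Kifer \cite{FK}, Ledrappier \cite{Led} and Le Page \cite{LP}; for $m=1$ it overlaps with \cite{HPRY,LLL,PSR}. We do not obtain a polynomial rate, and we do not treat finite elements or degenerate noises.

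The paper is organized as follows. Section \ref{s2} fixes the setting. Section \ref{s3} describes the algorithms and gives their basic estimates. The frequency bound is proved in section \ref{s4}, and the mixing estimate in section \ref{s5}. Section \ref{s6} contains the main theorem and its consequences. Two lemmas on the exact equation are proved in the Appendix.

Positive constants $C,c,\theta$ may vary between occurrences. They may depend on $\nu$, $f$, the noise, $m$ and $\gamma$, but not on $N$, $k$, the time or the initial data.

\section{Notations and preliminary results}\label{s2}

Let $H$ be the space of real square integrable functions with mean zero, with norm $|\cdot|$. Set $A=-\Delta$, and let $H^s$ be the Sobolev space with norm $\|z\|_s=|A^{s/2}z|$. The pairing $\langle y,z\rangle=\int yz$ is kept bilinear for complex functions, and a star denotes transposition. For $j\in\ZZ^2\setminus\{0\}$ let $e_j({\sf x})=e^{ij\cdot{\sf x}}/(2\pi)$. Let $P_r$ be the projection on the modes $|j|\le r$, and $H_r=P_rH$. Set
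\[
B(a,b)=(\nabla^\perp\Delta^{-1}a)\cdot\nabla b,\qquad \cB(a)b=B(a,b)+B(b,a).
\]
The operator $B(a,\cdot)$ is antisymmetric. With $\ell\wedge j=\ell_1j_2-\ell_2j_1$, we have
\begin{equation}\label{symbol}
B(e_\ell,e_j)=\frac{\ell\wedge j}{2\pi|\ell|^2}\,e_{\ell+j}.
\end{equation}
The usual product rules in Sobolev spaces give
\begin{align}
\|B(a,b)\|_{s-1}&\le C\|a\|_5\|b\|_s, &&0\le s\le6,\label{B1}\\
\|B(a,b)\|_{s}&\le C\|a\|_s\|b\|_5, &&-5\le s\le4,\label{B2}\\
\|B(a,b)\|_{s-1}&\le C\|a\|_s\|b\|_s, &&s>0,\label{B3}
\end{align}
and \eqref{B3} holds for $s=0$ with $\|\cdot\|_{-5/4}$ on the left. Integrating by parts, and using $B(w,w)={\rm curl\,div}(u\otimes u)$, we also have
\begin{gather}
|\langle B(a,b),\eta\rangle|+|\langle B(b,a),\eta\rangle|\le C\|a\|_{-1}|b|\,\|\eta\|_3,\label{B4}\\
|\langle B(a,b),\eta\rangle|\le\|\nabla\eta\|_{L^\infty}\|a\|_{-1}|b|,\qquad
|\langle\cB(a)b,\eta\rangle|\le C\|\nabla^2\eta\|_{L^\infty}\|a\|_{-1}\|b\|_{-1}.\label{B5}
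\end{gather}

The following assumption is in force throughout.

\smallskip
\noindent{\bf Condition (Q)} The force $f\in H$ is smooth. The process $W$ is an $H$-valued $(\cF_t)$-Wiener process whose covariance satisfies $Qe_j=q_j^2e_j$, where $q_{-j}=q_j$ and $c|j|^{-\alpha}\le q_j\le C|j|^{-\alpha}$ for some $\alpha>8$.
\smallskip

In particular $W$ is $H^7$-valued. For $w(0)=x\in X:=H^{\alpha-1}$, equation \eqref{NS} has a unique solution. It is continuous in $X$ and depends continuously on $x$ (see \cite{KS}); let $\cP_t$ be its transition kernel. Let $J(s,t)$ be the solution operator of
\begin{equation}\label{lin}
\partial_tv+\nu Av+\cB(w)v=0 .
\end{equation}
It is compact on $H$, and $\|J(s,t)\|\le\exp(C\int_s^t\|w\|_5)$. By backward uniqueness \cite{BT}, $J(s,t)$ and $J(s,t)^*$ are injective.

Equation \eqref{lin} makes sense for any path $w\in{\mathcal Y}:=L^2(0,1;H^1)$, since $\|\cB(w)v\|_{-1}\le C\|w\|_1|v|$. By the energy estimate, the corresponding operator $J^w=J(0,1)$ is a $C^1$ function of $w\in\mathcal Y$ in operator norm. The next two lemmas are proved in the Appendix.

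\begin{lemma}\label{bridge}
Equation \eqref{NS} has a unique invariant measure $\mu$, and
$\|\cP_n(x,\cdot)-\mu\|_{TV}\le C(1+|x|^2)e^{-cn}$. For the stationary solution, the conditional law of $w|_{[0,1]}$ given $(w(t))_{t\notin(0,1)}$ a.s.\ has full support in $\mathcal Y$.
\end{lemma}

\begin{lemma}\label{twist}
Let $v_1,\dots,v_d$ and $\xi_1,\dots,\xi_d$ be two linearly independent families in $H$. The set of matrices $\big(\langle J^wv_i,\xi_{i'}\rangle\big)_{i,i'}$, $w\in\mathcal Y$, has non-empty interior in $\RR^{d\times d}$.
\end{lemma}

For an $m$-dimensional space $V\subset H$, let $\det(J|V)\geq0$ be the factor by which $J$ multiplies volumes in $V$. Its supremum over $V$ is $\|\wedge^mJ\|$. For the stationary solution, Kingman's theorem defines the Lyapunov exponents $\lambda_1\ge\lambda_2\ge\cdots$ through the a.s.\ limits
\begin{equation}\label{Sigma}
\Sigma_m=\lambda_1+\dots+\lambda_m=\lim_{n\to\infty}\frac1n\ln\|\wedge^mJ(0,n)\| .
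\end{equation}
We measure frequencies by
\[
\Lambda(v)=\|v\|_1^2/|v|^2,\qquad \Lambda(V)=\max_{v\in V\setminus\{0\}}\Lambda(v),\qquad \Lambda(\{0\})=0.
\]
The sets $\{\Lambda\le r\}$ are compact in the Grassmannian of $m$-dimensional subspaces of $H$.

Finally, consider a family of random variables $Y$ attached to a solution, exact or numerical, with initial condition $x$. We write $Y=O_*(1)$ if
\[
\|Y\|_{L^p(\Omega)}\le C(p+|x|)^C\qquad\text{for all }p\ge2 .
\]
This class is stable under sums and products. Equivalently, $\PP(|Y|>r)\le Ce^{-r^\theta}$ for $r\ge C(1+|x|)^C$. We write $a\lesssim b$ for $a\le Ce^{C\sqrt{|x|}}\,b$. Thus $Y=O_*(1)$ implies $\PP(|Y|>r)\lesssim e^{-r^\theta}$ for all $r>0$.

\section{Space-time discretization}\label{s3}

\subsection{Description of the algorithms}
Fix $\gamma\ge1$. Let $1/k$ and $N$ be integers with
\begin{equation}\label{mesh}
N\le k^{-\gamma},\qquad\text{and set}\quad \eps=k+1/N,\quad t_l=lk .
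\end{equation}
We always assume that $\eps$ is small enough.

\smallskip
\noindent{\bf Algorithm 1.} {\it Let $w^0=x\in H_N$. For $l\ge1$ find $w^l\in H_N$ such that}
\begin{equation}\label{scheme}
w^l-w^{l-1}+k\nu Aw^l+kP_NB(w^{l-1},w^l)=P_N\big(kf+W(t_l)-W(t_{l-1})\big).
\end{equation}

On $H_N$ define
\begin{gather*}
T_l=P_NB(w^{l-1},\cdot),\qquad K_l=P_NB(\cdot,w^l),\\
R_0=(I+k\nu A)^{-1},\qquad R_l=(I+k\nu A+kT_l)^{-1}.
\end{gather*}
Since $T_l$ is antisymmetric, $\|R_l\|\le(1+k\nu)^{-1}$ and the scheme is well defined. The derivative of $w^l$ with respect to $x$ is
\[
J_l=S_l\cdots S_1,\qquad\text{where}\quad S_l=R_l(I-kK_l).
\]
The chain $(w^l)$ has a positive transition density. By Lemma \ref{moments} below it has an invariant measure $\mu^{N,k}$, which is therefore unique. Its Lyapunov exponents $\lambda_m^{N,k}$ are defined as in \eqref{Sigma}, from $t_l^{-1}\ln\|\wedge^mJ_l\|$. They are computed as follows \cite{BGGS}.

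\smallskip
\noindent{\bf Algorithm 2.} {\it Start from any orthonormal family of $m$ vectors of $H_N$. At step $l$, apply $S_l$ to the current family and orthonormalize the result by the Gram-Schmidt procedure. Let $a_i^l$ be the length by which the $i$-th vector is divided. For an integer $T\ge1$ return}
\[
\widehat\lambda_i(T)=\frac1T\sum_{1<t_l\le T+1}\ln a_i^l,\qquad i=1,\dots,m .
\]

Let $V$ be the span of the initial family and $V^l=J_lV$. For the exact flow and any $m$-dimensional $V\subset H$, let $V(t)=J(0,t)V$. For integers $n\ge0$ set
\[
\cL_n^{N,k}=\sum_{n<t_l\le n+1}\ln\det(S_l|V^{l-1}),\qquad \cL_n=\ln\det\big(J(n,n+1)|V(n)\big).
\]
Then $\widehat\lambda_1(T)+\dots+\widehat\lambda_m(T)=T^{-1}\sum_{n=1}^T\cL_n^{N,k}$.

\subsection{Intermediate results}

\begin{lemma}\label{moments}
Let $w(t)$ be the solution of \eqref{NS}, or that of \eqref{scheme} at grid times. For $p\ge2$ and $0\le s<\alpha$,
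\begin{equation}\label{mom}
\big(\EE|w(t)|^p\big)^{1/p}\le e^{-ct}|x|+Cp,\qquad \big(\EE\|w(t)\|_s^p\big)^{1/p}\le C(p+\|x\|_s)^C .
\end{equation}
Furthermore, given $t_*>0$, we have $\|w(t)\|_s=O_*(1)$ for $t\ge t_*$ and $k$ small enough.
\end{lemma}
\begin{proof}
For the scheme, $|w^l|\le(1+k\nu)^{-1}|w^{l-1}+kP_Nf+Z|$, where $Z$ is the projected Wiener increment. The inequality $\|Y+Z\|^2_{L^p}\le\|Y\|_{L^p}^2+(p-1)\|Z\|_{L^p}^2$, valid in Hilbert spaces when $\EE(Z|Y)=0$ (see \cite{Pi}), yields
$\|w^l\|_{L^p}^2\le(1+k\nu)^{-1}\|w^{l-1}\|_{L^p}^2+Ckp^2$. This proves the first bound.

Next write $w^l=R_0^lx+z^l-k\sum_{i=1}^lR_0^{l-i+1}P_NB(w^{i-1},w^i)$. Here $z^l$ is Gaussian, and its $L^p(\Omega;H^s)$ norm is at most $C\sqrt p$ for $s<\alpha$. We have $\|A^\beta R_0^l\|\le Ct_l^{-\beta}e^{-ct_l}$ for $0\le\beta<1$. By \eqref{B3} and Minkowski's inequality, a bound on $w$ in $L^{2p}(\Omega;H^\sigma)$ thus gives a bound on the sum in $L^p(\Omega;H^{\sigma+1/4})$. Finitely many iterations prove the second bound. For the last claim, restart this formula at a slightly later time in each iteration, and use the smoothing of $R_0^l$ for the first term. The proof for \eqref{NS} is the same, with It\^o's formula and the heat semi-group.
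\end{proof}

Note that \eqref{mom} implies $\EE\exp(C\sqrt{|w(t)|})\lesssim1$. Hence estimates written with $\lesssim$ can be combined with the Markov property, and integrated against $\mu$ or $\mu^{N,k}$.

The next lemma is a discrete form of the almost monotonicity of Dirichlet quotients \cite{BT}. Set $\kappa_l=1+\|w^{l-1}\|_5+\|w^l\|_5$.

\begin{lemma}\label{step}
We have $\|S_l\|\le1+Ck\kappa_l$. There is $c_0>0$ such that, if $k\kappa_l^2\le c_0$, every $z\in H_N\setminus\{0\}$ satisfies
\begin{gather}
\Lambda(S_lz)\le(1+Ck\kappa_l^2)\,\Lambda(z),\label{mono}\\
e^{-Ck(\kappa_l^2+\Lambda(z))}\le\frac{|S_lz|}{|z|}\le\frac{1+Ck\kappa_l}{1+k\nu\Lambda(S_lz)} .\label{loss}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{B2}, $I-kK_l$ changes the norms of $H$ and $H^1$ by a factor $1+O(k\kappa_l)$. This gives the first claim. The upper bound in \eqref{loss} follows by pairing $R_l^{-1}S_lz=(I-kK_l)z$ with $S_lz$.

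Write $R_l=R_0^{1/2}(I+k\widetilde T)^{-1}R_0^{1/2}$ with $\widetilde T=R_0^{1/2}T_lR_0^{1/2}$. The operator $R_0^{1/2}$ is a decreasing function of $A$, so it does not increase $\Lambda$. By Jensen's inequality, $|R_0^{1/2}z|^2\ge|z|^2/(1+k\nu\Lambda(z))$. The operator $\widetilde T$ is antisymmetric and $\|k\widetilde T\|\le C\sqrt k\kappa_l$. If $z=y+k\widetilde Ty$, it follows that $|z|^2\le(1+Ck\kappa_l^2)|y|^2$. Integration by parts gives $|\langle T_ly',Ay'\rangle|\le C\kappa_l\|y'\|_1^2$. Taking $y'=R_0^{1/2}y$, we get $\langle z,Ay\rangle\ge(1-Ck\kappa_l)\|y\|_1^2$, and so $\|y\|_1\le(1+Ck\kappa_l)\|z\|_1$. Composing the four factors of $S_l$ proves \eqref{mono} and the lower bound in \eqref{loss}.
\end{proof}

A rough bound is enough for the remaining steps.

\begin{lemma}\label{rough}
The operator $S_l$ is a.s.\ injective on $V^{l-1}$, and $\ln^-\det(S_l|V^{l-1})=\ln(1/k)\,O_*(1)$.
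\end{lemma}
\begin{proof}
Condition on $\cF_{t_{l-1}}$ and let $(v_i)$ be an orthonormal basis of $V^{l-1}$. Then $\det(S_l|V^{l-1})\ge\|R_l^{-1}\|^{-m}|\Pi|$, where $\Pi=\det\big(\langle(I-kK_l)v_i,v_{i'}\rangle\big)$. Set $b=(1+|w^{l-1}|)/k$. By \eqref{mesh}, $\|R_l^{-1}\|\le Cb^C$.

The vector $w^l$ is an affine function of a standard Gaussian vector $g$ of dimension at most $CN^2$. Hence $\Pi$ is a polynomial in $g$ of degree at most $m$. It equals $1$ at the point $g_0$ where $w^l=0$, and $|g_0|\le Cb^C$. Expanding $\Pi$ in Hermite polynomials gives $\|\Pi\|_{L^2}\ge cb^{-C}$. The Carbery-Wright inequality \cite{CW}, $\PP(|\Pi|\le\delta\|\Pi\|_{L^2})\le Cm\delta^{1/m}$, concludes the proof.
\end{proof}

We finally compare the two tangent flows on a finite interval $[0,n]$. Let $w$ solve \eqref{NS} from $x\in X$, and let $w^l$ solve \eqref{scheme} from $P_Nx$. Set $\bar w^l=P_Nw(t_l)$ and
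\begin{align*}
G&=\int_0^n\big(1+\|w(t)\|_5^2\big)dt+k\sum_{t_l\le n}\big(\|w(t_l)\|_5^2+\|w^l\|_5^2\big),\\
D&=\sum_{0<t_l\le n}\int_{t_{l-1}}^{t_l}\big(\|w(t)-\bar w^{l-1}\|_2^2+\|w(t)-\bar w^l\|_2^2\big)dt .
\end{align*}

\begin{lemma}\label{finite}
Let $n\geq1$ be an integer. Then $\|G\|_{L^p}\le Cn(p+\|x\|_5)^C$ and $\EE D\le Cn\eps(1+\|x\|_5)^C$. For $t_l\le n$ we have $\|J(0,t_l)\|+\|J_l\|\le e^{CG}$, and on the set $\{D\le\eps^{1/2}\}$,
\[
|J(0,t_l)v-J_lP_Nv|\le e^{CG}\eps^{1/32}\|v\|_1,\qquad v\in H^1 .
\]
\end{lemma}
\begin{proof}
The moment bounds follow from \eqref{mom} and \eqref{NS}, and the operator bounds from Lemma \ref{step}. Assume $D\le\eps^{1/2}$. The error $\bE^l=\bar w^l-w^l$ satisfies
\begin{gather*}
\bE^l=R_l\big(\bE^{l-1}-kP_NB(\bE^{l-1},\bar w^l)+r_l\big),\\
r_l=\int_{t_{l-1}}^{t_l}P_N\big[\nu A(\bar w^l-w(t))+B(\bar w^{l-1},\bar w^l)-B(w(t),w(t))\big]dt .
\end{gather*}
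By \eqref{B3}, $\sum|r_l|\le C(GD)^{1/2}$. Thus \eqref{B2} and Gronwall's lemma give $\max|\bE^l|\le e^{CG}\eps^{1/4}$. Interpolating between $H$ and $H^2$, we obtain
\begin{equation}\label{errH1}
\sum_l\int_{t_{l-1}}^{t_l}\big(\|w(t)-w^{l-1}\|_1+\|w(t)-w^l\|_1\big)dt\le e^{CG}\eps^{1/8}.
\end{equation}
Let $\|v\|_4\le1$, $v(t)=J(0,t)v$ and $\bar v^l=P_Nv(t_l)$. The energy estimate in $H^4$ gives $\|v(t)\|_4\le e^{CG}$. Hence \eqref{lin} gives $\|v(t)-\bar v^l\|_2\le e^{CG}\eps^{1/2}$ for $|t-t_l|\le k$. We have $\bar v^l=S_l\bar v^{l-1}+R_l\tilde r_l$, where
\[
\tilde r_l=\int_{t_{l-1}}^{t_l}P_N\big[\nu A(\bar v^l-v(t))+B(w^{l-1},\bar v^l)+B(\bar v^{l-1},w^l)-\cB(w(t))v(t)\big]dt .
\]
By \eqref{B3} and \eqref{errH1}, $\sum|\tilde r_l|\le e^{CG}\eps^{1/8}$. This proves the bound $e^{CG}\eps^{1/8}\|v\|_4$ for the error. For $v\in H^1$, split $v$ at the frequency $\eps^{-1/32}$.
\end{proof}

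\section{Frequency bounds for the tangent spaces}\label{s4}

The following proposition is the key estimate. It shows that the frequency of a tangent space falls from $e^\rho$ to a power of $\rho$ in a very short time, provided that the frequency of one of its hyperplanes is already controlled.

\begin{prop}\label{key}
Let $\rho$ be large enough, $k\le\rho^{-24}$ and $n=\lceil\rho^{-20}/k\rceil$. Let $U\subset V\subset H_N$ have dimensions $m-1$ and $m$. Suppose that
\[
\|x\|_5\le\rho,\qquad \Lambda(U)\le\rho^2,\qquad \Lambda(V)\le e^\rho .
\]
Then $\PP\big(\Lambda(J_nV)>\rho^{24}\big)\le Ce^{-\rho}$.
\end{prop}
\begin{proof}
We may assume $N>\rho^{12}$, since $\Lambda\le N^2$ on $H_N$. Set $L=e^\rho$, $M=\lceil\rho^3\rceil$ and $\tau=nk\le2\rho^{-20}$. The symbol $o(\cdot)$ refers to $\rho\to\infty$. In this proof $W$ stands for the Gaussian vector $(P_NW(t_l))_{l\le n}$, with norm $\|W\|_\star=\max_l\|P_NW(t_l)\|_7$. We have $\PP(\|W\|_\star>\rho)\le Ce^{-\rho}$.

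\smallskip
\noindent{\bf Part 1: A holomorphic function of the noise.}
Let $W$ be complex, with $\|W\|_\star<8\rho$. As long as $\|w^{l-1}\|_5\le11\rho$, \eqref{B1} and Young's inequality give
\[
{\rm Re}\,\langle(I+k\nu A\pm kT_l)z,A^s\bar z\rangle\ge(1-Ck\rho^2)\|z\|_s^2,\qquad0\le s\le5 .
\]
So $R_l$ and $R_l^*$ exist and have norm at most $1+Ck\rho^2$ on these spaces $H^s$. With $Z^l=P_N(t_lf+W(t_l))$, the difference $y^l=w^l-Z^l$ satisfies $y^l=R_l\big(y^{l-1}-k(\nu A+T_l)Z^l\big)$. By induction, $\|y^l\|_5\le2\rho$ and $\|w^l\|_5\le11\rho$ for $l\le n$. Hence $w^l$ and $J_l$ are holomorphic in $W$.

By \eqref{B2}, products of consecutive $S_l$ have norm at most $2$ on $H$ and $H^1$. Products of consecutive $S_l^*$ have norm at most $2$ on $H^s$ for $0\le s\le5$. For such $s$,
\begin{equation}\label{incr}
\begin{gathered}
\|(R_l^*-I)\xi\|_s\le Ck\rho\|\xi\|_{s+2},\\
\|(S_i^*\cdots S_l^*-I)\xi\|_s\le C(l-i+1)k\rho\,\|\xi\|_{s+2}.
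\end{gathered}
\end{equation}
Indeed $R_l^*-I=-kR_l^*(\nu A-T_l)$, and the second bound follows by a telescopic sum.

Let $U'=P_{2\rho}U$. For $u\in U$ we have $\langle u,P_{2\rho}u\rangle\ge\frac34|u|^2$. For $\zeta\in U'$, \eqref{incr} gives $|J_n^*\zeta-\zeta|\le C\tau\rho^3|\zeta|$. Hence the pairing $\langle J_nu,\zeta\rangle$ on the complexification of $U\times U'$ is non-degenerate, with a bounded inverse. Let $\mathcal E$ be the finite set of real and imaginary parts of the $e_p$, where $p=Mp_0$ or $p=2Mp_0$, and $p_0\in\{-1,0,1\}^2\setminus\{0\}$. For $e\in\mathcal E$ there is a unique $\zeta_e$ in the complexification of $U'$ such that
\[
\xi_e=e+\zeta_e\quad\text{annihilates}\quad J_nU .
\]
Let $v_*$ be a unit vector of $V$ orthogonal to $U$, and set $\Phi_e(W)=\langle J_nv_*,\xi_e\rangle$. The functions $\zeta_e$ and $\Phi_e$ are holomorphic and bounded by $C$ for $\|W\|_\star<8\rho$. By Cauchy's estimates, their first two derivatives are bounded by $C$ at points and in directions of norm at most $4\rho$. Note also that $\|\xi_e\|_s\le CM^s$ for $0\le s\le 6$.

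\smallskip
\noindent{\bf Part 2: On the bad set, $\Phi_e$ is small.}
In Parts 2 to 4 we fix a real $W$ in the set
\[
\Omega_\rho=\{\|W\|_\star\le\rho,\ \Lambda(J_nV)>\rho^{24}\}.
\]
Choose a unit vector $v\in V$ with $\Lambda(J_nv)>\rho^{24}$. Put $v^l=J_lv$ and $d=v^2-v^0$. By \eqref{mono}, $\Lambda(v^l)\ge\rho^{24}/2$ for $0\le l\le n$. Since $k\rho^{24}\le1$, \eqref{loss} yields $|v^l|\le(1-ck\rho^{24})|v^{l-1}|$. Therefore
\begin{equation}\label{tiny}
|v^n|\le e^{-c\rho^4},\qquad |d|\ge ck\rho^{24}.
\end{equation}
Write $v=av_*+u$ with $u\in U$. Then $|a|\le1$ and $\rho^{12}/2\le\|v\|_1\le|a|L^{1/2}+\rho$, so $|a|\ge L^{-1/2}$. For this fixed $v$, the identity $a\Phi_e=\langle J_nv,\xi_e\rangle$ holds for all values of the noise. In particular,
\begin{equation}\label{Phismall}
|\Phi_e(W)|\le e^{-\rho^3},\qquad e\in\mathcal E .
\end{equation}
Since $\|v\|_{-1}\ge1/\|v\|_1\ge L^{-1/2}$, we also have
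\begin{equation}\label{cM}
\cM:=M^2\|v\|_{-1}+M|d|\ge L^{-1/2}+ck\rho^{24}.
\end{equation}

\smallskip
\noindent{\bf Part 3: Transfer from high to low frequencies.}
Set
\[
\Gamma_\eta(\psi)=\langle B(\psi,v^2)+B(v,\psi),\eta\rangle=\langle\cB(\psi)v+B(\psi,d),\eta\rangle .
\]
We claim that there are $e\in\mathcal E$ and $\psi\in H_N\cap H_{L^2}$ such that
\begin{equation}\label{claim}
\|\psi\|_{-1}=1,\qquad\Gamma_e(\psi)\ge c\cM .
\end{equation}

First, the extreme frequencies contribute $o(\cM)$ to $\cM$. For a unit vector $g\in H_{20M}$ we have $\langle v,g\rangle=\langle v^n,g\rangle-\langle v,J_n^*g-g\rangle$ and $\langle d,g\rangle=\langle v,J_2^*g-g\rangle$. Hence \eqref{incr} with $s=1$ and \eqref{tiny} give
\[
|P_{20M}v|+|P_{20M}d|\le|v^n|+C\tau\rho M^3\|v\|_{-1}=o(\|v\|_{-1}).
\]
Since $\|v\|_1+\|d\|_1\le CL^{1/2}$, the modes $|j|>L^2$ contribute at most $CM^2L^{-3/2}$.

Now let $20M<|j|\le\min(N,L^2)$, and let $v_j,d_j$ be the coefficients of $e_j$ in $v,d$. For $\ell=p-j$, \eqref{symbol} gives
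\[
\Gamma_{e_{-p}}(|\ell|e_\ell)=\frac{p\wedge j}{2\pi|\ell|}\big(d_j+\beta(p)v_j\big),\qquad
\beta(p)=1-\frac{|\ell|^2}{|j|^2}=\frac{2p\cdot j-|p|^2}{|j|^2}.
\]
Choose $p=Mp_0$ making an angle between $\pi/8$ and $3\pi/8$ with $j$. Then $|p\wedge j|$ and $p\cdot j$ are at least $\frac38|p||j|$, and
\[
0<\beta(p)<\beta(2p)\le\frac{CM}{|j|},\qquad \beta(2p)-\beta(p)=\frac{2p\cdot j-3|p|^2}{|j|^2}\ge\frac{M}{2|j|}.
\]
In particular $\ell=p-j$ and $\ell'=2p-j$ are shorter than $j$, so they are retained by the cut-off. Solving the two equations for $(v_j,d_j)$ yields
\[
M^2|j|^{-1}|v_j|+M|d_j|\le C\big|\Gamma_{e_{-p}}(|\ell|e_\ell)\big|+C\big|\Gamma_{e_{-2p}}(|\ell'|e_{\ell'})\big| .
\]
The functions $|\ell|e_\ell$ are orthonormal in $H^{-1}$. Summing the squares over $j$ and taking real and imaginary parts proves \eqref{claim}.

Fix these $e$ and $\psi$, and set $\eta^l=R_l^*S_{l+1}^*\cdots S_n^*\xi_e$. By \eqref{incr},
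\begin{equation}\label{eta}
\|\eta^1-\xi_e\|_4\le C\tau\rho M^6\le C,\qquad\|\eta^l-\eta^1\|_3\le Clk\rho M^5 .
\end{equation}
Bernstein's inequality gives $\|\nabla\zeta_e\|_{L^\infty}\le C\rho^2=o(M)$ and $\|\nabla^2\zeta_e\|_{L^\infty}\le C\rho^3=o(M^2)$. Thus \eqref{B5} shows that $\Gamma_{\eta^1-e}(\psi)=o(\cM)$, and hence
\begin{equation}\label{Gamma}
\Gamma_{\eta^1}(\psi)\ge c\cM .
\end{equation}

\smallskip
\noindent{\bf Part 4: On the bad set, the gradient is not small.}
Vary the increments of $W$ in a direction $h=(h_l)\in H_N^n$. The variation of $w^l$ solves $\phi^l=S_l\phi^{l-1}+R_lh_l$, $\phi^0=0$. Differentiating the recursion for $v^l$ gives
\begin{equation}\label{Delta}
\delta(h):=\langle(D_hJ_n)v,\xi_e\rangle=-k\sum_{l=1}^n\big\langle B(\phi^{l-1},v^l)+B(v^{l-1},\phi^l),\eta^l\big\rangle .
\end{equation}
Write $\delta(h)=\sum_l\langle g_l,h_l\rangle$ with $g_l\in H_N$. By \eqref{B4}, $|\delta(h)|\le C\tau M^3\sum|h_l|$, so $|g_l|\le1$.

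Let $n_1=\lceil L^{-4}/k\rceil\le n/2$, $\tau_1=n_1k$ and $\chi_l=(1-|l-n_1|/n_1)^+$. We obtain $\phi^l=\chi_l\psi$ by choosing
\[
h_l=(\chi_l-\chi_{l-1})\psi+k\chi_l(\nu A+T_l)\psi+k\chi_{l-1}K_l\psi .
\]
Since $\|\psi\|_3\le L^8$, we have $k^{-1}\sum\|h_l\|_1^2\le CL^{16}/\tau_1\le CL^{20}$. For this choice,
\[
\delta(h)=-k\sum_{l=1}^{2n_1-1}\chi_l\big[\langle B(\psi,v^{l+1}),\eta^{l+1}\rangle+\langle B(v^{l-1},\psi),\eta^l\rangle\big].
\]
We compare each bracket with $\Gamma_{\eta^1}(\psi)$, using \eqref{B4} and \eqref{cM}. By \eqref{eta}, replacing $\eta^l,\eta^{l+1}$ by $\eta^1$ costs at most $C\rho^{16}(k+L^{-4})=o(\cM)$. If $n_1=1$ nothing else has to be replaced. If $n_1>1$, then $\tau_1\le2L^{-4}$. For $l\le2n_1$, \eqref{incr} and duality give $\|v^l-v\|_{-2}\le C\tau_1\rho$, while $\|v^l-v\|_1\le CL^{1/2}$. By interpolation $|v^l-v|\le C\rho L^{-1}$. So replacing $v^{l+1},v^{l-1}$ by $v^2,v$ costs at most $C\rho M^3L^{-1}=o(\cM)$.

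Since $\sum\chi_l=n_1$, \eqref{Gamma} yields $|\delta(h)|\ge c\tau_1\cM\ge cL^{-9/2}$. The Cauchy-Schwarz inequality gives $k\sum\|g_l\|_{-1}^2\ge cL^{-29}$. Interpolating between $H$ and $H^{-\alpha}$ and using Condition (Q), we conclude that
\begin{equation}\label{sigma}
\sigma^2:=k\sum_{l=1}^n|Q^{1/2}g_l|^2\ge L^{-30\alpha}.
\end{equation}

\smallskip
\noindent{\bf Part 5: Conclusion.}
Let $W'$ be an independent copy of $W$, with increments $h'$. Given $W\in\Omega_\rho$, the variable $\delta(h')$ is centered Gaussian with variance $\sigma^2$, and
\[
a\,D\Phi_e(W)W'=\delta(h')+\langle v^n,D\zeta_e(W)W'\rangle .
\]
With conditional probability at least $1/2$ we have $\|W'\|_\star\le\rho$ and $|\delta(h')|\ge\sigma/2$. Then \eqref{tiny} and \eqref{sigma} imply $|D\Phi_e(W)W'|\ge b:=L^{-16\alpha}$. By \eqref{Phismall}, $\PP(\Omega_\rho)\le2\sum_e\PP((W,W')\in{\mathcal A}_e)$, where ${\mathcal A}_e$ is defined by
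\[
\|W\|_\star\le\rho,\quad\|W'\|_\star\le\rho,\quad|\Phi_e(W)|\le e^{-\rho^3},\quad|D\Phi_e(W)W'|\ge b .
\]
We bound these probabilities by a Gaussian rotation, as in \cite{Ka}. The pair
\[
(W_\varphi,W'_\varphi)=(W\cos\varphi+W'\sin\varphi,\ W'\cos\varphi-W\sin\varphi)
\]
has the law of $(W,W')$. If it belongs to ${\mathcal A}_e$ for some $\varphi$, then $\|W\|_\star,\|W'\|_\star\le2\rho$. In that case $g(\varphi)=\Phi_e(W_\varphi)$ satisfies $g'(\varphi)=D\Phi_e(W_\varphi)W'_\varphi$ and $|g''|\le C$ on the whole circle. Cut the circle into arcs of length $cb$. On an arc where $|g'|$ reaches $b$, we have $|g'|\ge b/2$ throughout, so $|g|\le e^{-\rho^3}$ on a set of length at most $4e^{-\rho^3}/b$. Averaging over $\varphi$ gives $\PP((W,W')\in{\mathcal A}_e)\le Ce^{-\rho^3}b^{-2}\le Ce^{-\rho}$. This completes the proof.
\end{proof}

Iterating this estimate removes all assumptions on the initial space.

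\begin{theorem}\label{freq}
Fix $m$ and $t_*>0$. Uniformly in the initial $m$-dimensional space $V$,
\[
\Lambda(V^l)=O_*(1)\quad\text{for }t_l\ge t_*,\qquad\Lambda(V(t))=O_*(1)\quad\text{for }t\ge t_* .
\]
Furthermore, $\cL_n^{N,k}=O_*(1)$ and $\cL_n=O_*(1)$ for $n\ge1$.
\end{theorem}
\begin{proof}
For the scheme we argue by induction on $m$, the case $m=0$ being empty. Fix a hyperplane $U$ of $V$ and let $\rho\ge C(1+|x|)^C$. Set $\rho_i=2^i\rho$, and let $i_*$ be the first index with $\rho_{i_*}^{48\gamma}\ge N^2$. For $i<i_*$, \eqref{mesh} gives $k\le\rho_i^{-24}$. Define $l_0=l$ and $l_{i+1}=l_i-\lceil\rho_i^{-20}/k\rceil$ for $i<i_*$. For large $\rho$ all the times $t_{l_i}$ exceed $t_*/2$, and $\rho_{i+1}^{48\gamma}\le e^{\rho_i}$.

Let $\pi_i=\PP(\Lambda(V^{l_i})>\rho_i^{48\gamma})$. Proposition \ref{key} and the Markov property yield
\[
\pi_i\le\pi_{i+1}+\PP\big(\|w^{l_{i+1}}\|_5>\rho_i\big)+\PP\big(\Lambda(J_{l_{i+1}}U)>\rho_i^2\big)+Ce^{-\rho_i}\le\pi_{i+1}+Ce^{-\rho_i^\theta},
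\]
where we used Lemma \ref{moments} and the induction hypothesis. Since $\pi_{i_*}=0$, we get $\pi_0\le Ce^{-\rho^\theta}$, which is the first claim.

Let $N=1/k\to\infty$ and $t_l\to t$. By Lemma \ref{finite} and density, $J_lP_Nv\to J(0,t)v$ in probability for every $v\in H$. Since $J(0,t)$ is injective and $\Lambda$ is lower semi-continuous, Fatou's lemma gives the second claim.

By \eqref{lin}, $|\cL_n|\le C\int_n^{n+1}\big(\Lambda(V(t))+\|w(t)\|_5\big)dt$. For the scheme, Lemma \ref{step} and the bound $1_{\{k\kappa_l^2>c_0\}}\le Ck^2\kappa_l^4$ give
\[
|\ln\det(S_l|V^{l-1})|\le Ck\big(\kappa_l^2+\Lambda(V^{l-1})\big)+Ck^2\kappa_l^4\ln^-\det(S_l|V^{l-1}).
\]
By Lemma \ref{rough}, this is $k\,O_*(1)$. Summing over $l$ concludes the proof.
\end{proof}

\section{Long time behavior of the exact tangent flow}\label{s5}

In this section we prove that $\EE\cL_n$ converges to $\Sigma_m$, with a speed which does not depend on $V$. Theorem \ref{freq} gives $\EE\ln\|\wedge^mJ(1,n+1)\|\ge-Cn$ for the stationary solution, so all the $\lambda_m$ are finite.

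Let $\vartheta$ be the unit shift on the space of stationary paths $\omega=(w(t))_{t\in\RR}$. We use the multiplicative ergodic theorem for compact injective operators \cite{Ru,LL}. It states that $\lambda_m\to-\infty$ and that, whenever $\lambda_d>\lambda_{d+1}$, there is a measurable splitting $H=E_d(\omega)\oplus F_d(\omega)$ with $\dim E_d=d$ and
\[
J(0,1)E_d(\omega)=E_d(\vartheta\omega),\qquad J(0,1)^{-1}F_d(\vartheta\omega)=F_d(\omega).
\]
The exponents on $E_d$ are $\lambda_1,\dots,\lambda_d$, and the norm on $F_d$ grows at rate $\lambda_{d+1}$. The space $F_d$ is characterized by the growth of forward orbits, and $E_d$ by that of backward orbits. Hence $F_d$ depends only on $(w(t))_{t\ge0}$, and $E_d$ only on $(w(t))_{t\le0}$. We set $E_0=\{0\}$ and $F_0=H$.

We also use Ledrappier's theorem \cite{Led} (see also \cite{AV}). Let $\vartheta$ be an invertible measure preserving map of a Lebesgue space. Let $\mathcal G$ be a $\sigma$-algebra with $\vartheta^{-1}\mathcal G\subset\mathcal G$, whose iterates generate the full $\sigma$-algebra. Let $g$ be a $\mathcal G$-measurable invertible matrix such that $\ln\|g^{\pm1}\|$ are integrable and all the Lyapunov exponents are equal. Then every measurable family of probability measures on projective space with $g(\omega)_*\eta(\omega)=\eta(\vartheta\omega)$ is $\mathcal G$-measurable.

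\begin{prop}\label{gap}
For every $m$ we have $\lambda_m>\lambda_{m+1}$.
\end{prop}
\begin{proof}
Suppose that $\lambda_{d'+1}=\dots=\lambda_d$ is a maximal block with $d-d'\ge2$. Consider the maps induced by $J(0,1)$ on $E_d$ and on $H/F_d$. The logarithms of their determinants have integrable positive parts and finite ergodic averages, so they are integrable. Hence these maps and their inverses have log-integrable norms. The same follows for the maps induced on $E_d/E_{d'}$ and on $F_{d'}/F_d$. Both spaces are canonically isomorphic to $E_d\cap F_{d'}$, and carry a single exponent.

By compactness there is an invariant family $\eta^-(\omega)$ on the projective space of $E_d/E_{d'}$. Let $\eta^+(\omega)$ be its image on that of $F_{d'}/F_d$. Ledrappier's theorem for $\vartheta^{-1}$ shows that $\eta^-$ depends only on the past. For $\vartheta$, it shows that $\eta^+$ depends only on the future.

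Condition on $(w(t))_{t\notin(0,1)}$. This fixes $E_{d'},E_d,\eta^-$ at $\omega$, and $F_{d'},F_d,\eta^+$ at $\vartheta\omega$. Call a linear map $g:E_d(\omega)\to H/F_d(\vartheta\omega)$ regular if it is invertible and $gE_{d'}$ is a complement of $F_{d'}/F_d$. It then induces an isomorphism $\hat g:E_d/E_{d'}\to F_{d'}/F_d$, which is a Schur complement in adapted bases. Let $Z$ be the open set of regular maps with $\hat g_*\eta^-\ne\eta^+$. No probability measure on a projective space of positive dimension is invariant under a neighborhood of the identity in the linear group. Hence $Z$ is dense.

By Lemma \ref{twist}, the open set of paths $w\in\mathcal Y$ for which $J^w$ induces an element of $Z$ is non-empty. By Lemma \ref{bridge}, it has positive conditional probability. But by invariance, $J(0,1)$ a.s.\ induces a regular map sending $\eta^-(\omega)$ to $\eta^+(\vartheta\omega)$. This is a contradiction.
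\end{proof}

\begin{lemma}\label{LLN}
For every $r>0$, uniformly in $|x|\le r$ and in $V$,
\[
\lim_{n\to\infty}\frac1n\sum_{i=1}^n\EE\cL_i=\Sigma_m,\qquad\limsup_{n\to\infty}\frac1n\EE\ln\|\wedge^mJ(1,n+1)\|\le\Sigma_m .
\]
Furthermore, the chain $(w(n),V(n))$ has an invariant law under which $\EE\cL_0=\Sigma_m$.
\end{lemma}
\begin{proof}
We follow the scheme of \cite{FK}. Take a sequence of initial data with $|x|\le r$, and average the laws of $(w(i),V(i))$ over $1\le i\le n$, with $n\to\infty$. By Lemma \ref{moments} and Theorem \ref{freq} these averages are tight, and $\cL_0$ is bounded in $L^2$ under them. The chain is Feller and $\cL_0$ is continuous in $(x,V)$. So along a subsequence they converge to an invariant law $\hat\mu$, and $n^{-1}\sum\EE\cL_i$ converges to the mean of $\cL_0$ under $\hat\mu$. We must show that this mean is $\Sigma_m$.

The first marginal of $\hat\mu$ is $\mu$. Let $\pi(x,V)$ be the probability of the event $\{V\cap F_m=\{0\}\}$ when $w(0)=x$. This event coincides with $\{J(0,1)V\cap F_m(\vartheta\omega)=\{0\}\}$. Conditioning on $w(0)$ and $(w(t))_{t\ge1}$, Lemmas \ref{bridge} and \ref{twist} show that $\pi>0$ $\hat\mu$-a.s. The event is shift invariant, so the martingale $\pi(w(n),V(n))$ converges to its indicator function. By stationarity $\pi\in\{0,1\}$ a.s., and hence $\pi=1$. On this event $V$ is a graph over $E_m$, so $n^{-1}\sum_{i<n}\cL_i\to\Sigma_m$. Birkhoff's theorem identifies the mean.

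For the upper bound, cut $[1,n+1]$ into blocks of fixed length $n_0$ and use submultiplicativity. By Lemmas \ref{bridge} and \ref{moments}, the upper limit is at most the stationary mean of $n_0^{-1}\ln\|\wedge^mJ(0,n_0)\|$. Then let $n_0\to\infty$.
\end{proof}

\begin{theorem}\label{mixing}
For every $x\in X$, every $m$-dimensional $V\subset H$ and $n\ge1$,
\[
|\EE\cL_n-\Sigma_m|\lesssim e^{-n^\theta}.
\]
\end{theorem}
\begin{proof}
\noindent{\bf Part 1: Loss of memory of the initial space.}
We adapt the contraction argument of \cite{LP}. Let ${\rm d}(U,U')$ be the sine of the angle between the lines of $\wedge^mH$ defined by $U$ and $U'$. The product of the two largest singular values of $\wedge^mJ$ is $\|\wedge^{m-1}J\|\,\|\wedge^{m+1}J\|$. Therefore
\[
{\rm d}(JU,JU')\le e^{-Y}{\rm d}(U,U'),\qquad Y=\ln\frac{\det(J|U)\det(J|U')}{\|\wedge^{m-1}J\|\,\|\wedge^{m+1}J\|}.
\]
Take two initial spaces $V,V'$ and the same $x$. Let $Y(s,t)$ be this quantity for $J(s,t)$, $V(s)$ and $V'(s)$. Theorem \ref{freq}, in dimensions $m-1$, $m$ and $m+1$, gives $Y(s,t)=(t-s)O_*(1)$ for integers $1\le s<t$. Let $g=\lambda_m-\lambda_{m+1}>0$. Using Lemma \ref{LLN} when $|x|\le r$, and the previous bound otherwise, we find constants $C_1$ and $q\geq2$ with the following property. For every $r\ge1$, if $n_0$ is large enough, then
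\begin{equation}\label{drift}
\EE Y(1,n_0+1)\ge n_0\big(g/2-C_1|x|^q/r\big)\qquad\text{for all }x,V,V'.
\end{equation}
By \eqref{mom}, we also have $\EE|w(n_0)|^q\le\frac12|x|^q+C_2$ for large $n_0$, with $C_2$ independent of $n_0$. Fix $r\ge\max(1,8C_1C_2/g)$, and then $n_0$.

By Burkholder's inequality, a sum of $I$ martingale differences which are $O_*(1)$ is $\sqrt I\,O_*(1)$. Hence
\[
\sum_{i<I}|w(in_0)|^q\le2C_2I+\sqrt I\,O_*(1).
\]
Let $Y_i=Y(in_0+1,(i+1)n_0+1)$. For $i$ of a given parity, the variables $Y_i-\EE(Y_i|\cF_{in_0})$ are martingale differences. Thus \eqref{drift} and the Markov property give $\sum_{i<I}Y_i\ge n_0gI/4-\sqrt I\,O_*(1)$. Adding the last incomplete block, we obtain
\[
{\rm d}(V(n),V'(n))\le\exp\big(-cn+\sqrt n\,O_*(1)\big).
\]
Let $\cL_n'$ be defined from $V'$. The numbers $e^{\cL_n}$ and $e^{\cL_n'}$ differ by at most $2\|J(n,n+1)\|^m\,{\rm d}(V(n),V'(n))$. Hence $|\cL_n-\cL_n'|\le\exp(-cn+\sqrt n\,O_*(1))$, and this is at most $e^{-cn/2}$ outside a set of probability $\lesssim e^{-n^\theta}$. On that set we use the Cauchy-Schwarz inequality and Theorem \ref{freq}. This gives
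\begin{equation}\label{memory}
\EE|\cL_n-\cL_n'|\lesssim e^{-n^\theta}.
\end{equation}

\noindent{\bf Part 2: Loss of memory of the initial vorticity.}
Let $h_n(x,V)=\EE\cL_n$ and fix a space $V_0$. For $n\ge2$ write $n=n'+n''$ with $n'=\lfloor n/2\rfloor$. Then $h_n(x,V)=\EE h_{n''}(w(n'),V(n'))$. By \eqref{memory} we may replace $V(n')$ by $V_0$, with an error $\lesssim e^{-n^\theta}$. Since $|h_{n''}(y,V_0)|\le C(1+|y|)^C$, Lemma \ref{bridge} and the Cauchy-Schwarz inequality then allow us to replace the law of $w(n')$ by $\mu$. Thus $|h_n(x,V)-b_n|\lesssim e^{-n^\theta}$ for a number $b_n$ independent of $(x,V)$. Integrating against the invariant law of Lemma \ref{LLN} gives $|b_n-\Sigma_m|\le Ce^{-n^\theta}$.
\end{proof}

\section{Convergence in $L^2(\Omega)$}\label{s6}

We can now state the main result.

\begin{theorem}\label{main}
Let Condition {\bf (Q)} hold, and fix $\nu>0$, $\gamma\ge1$ and $m\ge1$. There exist $C,\theta,\eps_0>0$ with the following properties, whenever $N\le k^{-\gamma}$ and $\eps=k+1/N\le\eps_0$.

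(i) For every $x\in H_N$, every initial orthonormal family in $H_N$ and every integer $T\ge1$, the output of Algorithm 2 satisfies
\begin{equation}\label{strong}
\EE\big|\widehat\lambda_m(T)-\lambda_m\big|^2\le Ce^{C\sqrt{|x|}}\Big[\frac1T+\exp\big(-|\ln\eps|^\theta\big)\Big].
\end{equation}

(ii) The Lyapunov exponents of Algorithm 1 satisfy
\begin{equation}\label{spectrum}
\big|\lambda_m^{N,k}-\lambda_m\big|\le C\exp\big(-|\ln\eps|^\theta\big).
\end{equation}
\end{theorem}

\begin{remark}
(i) There is no relation between $T$ and the mesh. Thus \eqref{strong} holds at times when the numerical trajectory need not be close to the exact one.

(ii) The rate has the same form as the finite time rate of \cite{BM1} for an additive noise and general finite elements. We do not know whether it can be made polynomial. Our argument would need exponential moments of $\cL_n$, whereas Theorem \ref{freq} gives stretched exponential ones.
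\end{remark}

\begin{proof}
Set ${\rm err}=\exp(-|\ln\eps|^\theta)$. Taking differences, it is enough to treat the sums of the first $m$ exponents.

\smallskip
\noindent{\bf Part 1: Estimate of the bias.} We claim that for all initial data and $n\ge2$,
\begin{equation}\label{bias}
\big|\EE\cL_n^{N,k}-\Sigma_m\big|\lesssim e^{-n^\theta}+{\rm err}.
\end{equation}
Let $n_*=\lfloor|\ln\eps|^{1/2}\rfloor$. The case $n>n_*$ follows from the case $n=n_*$ by the Markov property at time $n-n_*$. So let $2\le n\le n_*$.

Let $(y,U)$ be the state of the scheme and of its tangent space at time $1$. By Lemma \ref{moments} and Theorem \ref{freq}, $\|y\|_5+\Lambda(U)=O_*(1)$. Start \eqref{NS} and \eqref{lin} at time $1$ from $(y,U)$, with the same noise. Let $\cL'$ be the logarithmic growth of volume of this exact flow on $[n,n+1]$. Theorem \ref{mixing} gives $|\EE\cL'-\Sigma_m|\lesssim e^{-n^\theta}$.

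Apply Lemma \ref{finite} on $[1,n+1]$, and set
\[
Z=G+\Lambda(U)+\sum_{i=1}^n|\cL_i^{N,k}|=n\,O_*(1).
\]
For a small constant $c_1$, we localize on the set
\[
\Omega_\eps=\{D\le\eps^{1/2},\ Z\le c_1|\ln\eps|\}.
\]
Since $n\le|\ln\eps|^{1/2}$, we have $\PP(\Omega_\eps^c)\lesssim{\rm err}$. Consider the determinants on $U$ of the exact and numerical tangent maps, from time $1$ to time $n$ or $n+1$. On $\Omega_\eps$ they differ by at most $e^{CZ}\eps^{1/32}$, and the numerical ones are at least $e^{-Z}$. If $c_1$ is small enough, this yields $|\cL'-\cL_n^{N,k}|\le\eps^{1/64}$ on $\Omega_\eps$. On the complement we use the Cauchy-Schwarz inequality, since both variables are $O_*(1)$. This proves \eqref{bias}.

\smallskip
\noindent{\bf Part 2: Estimate of the mean square error.} Let $\Xi_n=\cL_n^{N,k}-\Sigma_m$. For $n\ge1$ we have $\Xi_n=O_*(1)$, and $\Xi_n$ is $\cF_{n+1}$-measurable. For $n'\ge n+3$, condition on $\cF_{n+1}$ and apply \eqref{bias}. This gives
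\[
|\EE(\Xi_n\Xi_{n'})|\lesssim e^{-(n'-n-1)^\theta}+{\rm err}.
\]
Summing over $1\le n,n'\le T$ yields $\EE|T^{-1}\sum_{n=1}^T\Xi_n|^2\lesssim T^{-1}+{\rm err}$, which proves (i).

\smallskip
\noindent{\bf Part 3: Exponents of the scheme.} Let $x$ have law $\mu^{N,k}$, and let the initial family be uniformly distributed and independent of $(x,W)$. The ratio $\det(J_l|V)/\|\wedge^mJ_l\|$ lies between $1$ and the determinant of the projection of $V$ on the first $m$ singular directions of $J_l$. The law of this determinant does not depend on $l$ and does not charge $0$. Hence $T^{-1}\sum_{n=1}^T\cL_n^{N,k}$ converges in probability to $\lambda_1^{N,k}+\dots+\lambda_m^{N,k}$. Fatou's lemma and Part 2 give (ii), after decreasing $\theta$.
\end{proof}

\begin{coro}
(i) The exponents $\lambda_m^N$ of the continuous time Galerkin truncation of \eqref{NS} on $H_N$ satisfy $|\lambda_m^N-\lambda_m|\le C\exp(-(\ln N)^\theta)$ for large $N$.

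(ii) Let $\eps\to0$ under \eqref{mesh}. Then $\lambda_1>0$ if and only if $\liminf\lambda_1^{N,k}>0$. The sum of the positive exponents of the scheme converges to that of \eqref{NS}, at the rate \eqref{spectrum}. If $\lambda_1\neq0$, so does the Kaplan-Yorke dimension.
\end{coro}
\begin{proof}
(i) Fix $N$ and let $k\to0$. The proof of Lemma \ref{finite} applies with the Galerkin solution in place of $w$ and with $k$ in place of $\eps$. So \eqref{strong} passes to the limit by Fatou's lemma, and Part 3 above can be repeated.

(ii) Choose $m$ such that $\Sigma_m<0$. For small $\eps$, these quantities depend only on the first $m$ exponents. The Kaplan-Yorke dimension is the largest zero of the concave piecewise linear interpolation of $0,\Sigma_1,\Sigma_2,\dots$ When $\lambda_1\ne0$, it is a locally Lipschitz function of the exponents.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{bridge}}
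The first statement is classical for such noises \cite{FM,GoM}. We include its proof because its two ingredients are needed for the second statement.

{\it Support.} The stochastic convolution $z$ has full support among the continuous $X$-valued paths starting at $0$. By \eqref{B3}, every continuous path starting at $x$ solves the mild form of \eqref{NS} for some such $z$, and the solution is continuous in $z$. Hence $w$ has full support among the continuous $X$-valued paths starting at $x$.

{\it Continuity in total variation.} Fix $t>0$, let $w$ start at $x$, and set $\chi(s)=1-s/t$. For $y\in X$ solve
\[
\partial_s\delta+\nu A\delta+\cB(w)\delta+\chi B(\delta,\delta)=0,\qquad\delta(0)=y-x .
\]
Then $w+\chi\delta$ starts at $y$, ends at $w(t)$, and solves \eqref{NS} with the extra drift $-\delta/t$. Stop when $\|w\|_X$ reaches $r$. If $y$ is close to $x$, the energy estimate in $X$ and \eqref{B3} show that $\delta$ exists until then, with $\int\|\delta\|_\alpha^2\le C(r,t)\|y-x\|_X^2$. Girsanov's theorem and Pinsker's inequality give
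\[
\|\cP_t(x,\cdot)-\cP_t(y,\cdot)\|_{TV}\le\PP\Big(\sup_{s\le t}\|w(s)\|_X\ge r\Big)+C(r,t)\|y-x\|_X .
\]
So $\cP_t(x,\cdot)$ is continuous in $x$ in total variation. By the Doob-Khasminskii theorem, all the measures $\cP_t(x,\cdot)$, $t>0$, are equivalent.

By Lemma \ref{moments}, from $\{|x|\le r\}$ the solution is in a fixed compact subset of $X$ at time $1$, with probability at least $1/2$. From there it reaches any given ball with a probability bounded from below. On a small ball, the transition measures are close in total variation. Harris' theorem \cite{HM}, with the Lyapunov function $|x|^2$, now gives the first statement.

{\it Conditional support.} By the Markov property it is enough to condition on $(w(0),w(1))$. Let $O$ be a ball of $\mathcal Y$ with smooth center $\bar w$ and radius $3a$. We claim that
\begin{equation}\label{pos}
\mu(\Gamma)>0\quad\Longrightarrow\quad\PP_x(w\in O,\ w(1)\in\Gamma)>0\quad\text{for all }x .
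\end{equation}
Write $[w]_s^t$ for the norm of $L^2(s,t;H^1)$, and set $\pi_t(y)=\PP_y([w]_0^t<a,\ w(t)\in\Gamma)$.

The set $\{\pi_t>0\}$ is open. Indeed, if $\pi_t(y)>0$, there are $a'<a$ and a small $s>0$ such that
\[
\PP_y\big([w]_s^t<a',\ w(t)\in\Gamma\big)>\PP_y\big([w]_0^s\ge a-a'\big).
\]
The left side is continuous in $y$, by the continuity of $\cP_s$. The right side is upper semi-continuous. So the inequality holds near $y$, and it implies $\pi_t>0$.

Since $\int\pi_t\,d\mu\to\mu(\Gamma)$ as $t\to0$, we can choose $t$ such that $\{\pi_t>0\}$ is non-empty and $[\bar w]_{1-t}^1<a$. By the support property, with positive probability $[w-\bar w]_0^{1-t}<a$ and $\pi_t(w(1-t))>0$. The Markov property gives \eqref{pos}.

Apply \eqref{pos} to the set $\Gamma_x$ of those $y$ for which $\PP(w\in O\,|\,w(0)=x,w(1)=y)=0$. We get $\mu(\Gamma_x)=0$, and hence $\cP_1(x,\Gamma_x)=0$, for $\mu$-a.e.\ $x$. Letting $O$ run over a countable base completes the proof. \qed

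\subsection{Proof of Lemma \ref{twist}}
We find a path at which the derivative of the matrix is onto. Commutators of $A$ with the linearized nonlinearity were used in \cite{BPS} for Galerkin truncations. Here the decay of the Fourier coefficients replaces the computer algebra of that paper.

Let $\phi_0=0$, and let $\phi_1,\phi_2,\dots$ enumerate the real and imaginary parts of the functions $e^{-|\ell|^2}e_\ell$. Choose a partition of $[0,1]$ into measurable sets $I_0,I_1,\dots$, each of which meets every interval in positive measure. Set $w=\phi_i$ on $I_i$. For this path let $v_i(t)=J(0,t)v_i$ and $\xi_i(t)=J(t,1)^*\xi_i$. By backward uniqueness, both families remain linearly independent. The coefficients of $w$ decay faster than any exponential, so the energy estimate with Gevrey weights \cite{FT} gives
\begin{equation}\label{gevrey}
|e^{tA^{1/2}}v_i(t)|+|e^{(1-t)A^{1/2}}\xi_i(t)|\le C .
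\end{equation}
The derivative of the matrix in a direction $\phi$ has entries $-\int_0^1\langle\cB(\phi(t))v_i(t),\xi_{i'}(t)\rangle dt$. Suppose that its range is orthogonal to a real matrix $(a_{ii'})\ne0$. For an operator $Z$ of finite order set
\[
g_Z(t)=\sum_{i,i'}a_{ii'}\langle Zv_i(t),\xi_{i'}(t)\rangle,\qquad0<t<1 .
\]
This function is locally Lipschitz. Let $\mathfrak a$ be the complex vector space of those $Z$ for which $g_Z\equiv0$. It contains all the operators $\cB_\ell:=\cB(e_\ell)$.

Almost everywhere on $I_i$ we have $g_Z'=g_{[\nu A+\cB(\phi_i),Z]}$. If $Z\in\mathfrak a$, the right side vanishes on a dense set, and hence everywhere. So $\mathfrak a$ is stable under commutation with $A$ and with every $\cB_\ell$. By the Jacobi identity it contains
\begin{equation}\label{brackets}
\big[({\rm ad}\,A)^b\cB_\ell,\ ({\rm ad}\,A)^{b'}\cB_{\ell'}\big]\qquad\text{for all integers }b,b'\ge0 .
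\end{equation}

Fix $t\in(0,1)$ and let $\Theta(j,j')=\sum a_{ii'}\langle v_i(t),e_{-j}\rangle\langle e_{j'},\xi_{i'}(t)\rangle$. By linear independence $\Theta\not\equiv0$, and by \eqref{gevrey} it decays exponentially. By \eqref{symbol},
\[
\cB_\ell e_j=c(j,\ell)e_{j+\ell},\qquad c(j,\ell)=\frac{\ell\wedge j}{2\pi}\big(|\ell|^{-2}-|j|^{-2}\big),
\]
and ${\rm ad}\,A$ multiplies this coefficient by $|j+\ell|^2-|j|^2$. Terms involving the mode $0$ are taken to be zero.

Let $\ell\wedge\ell'\ne0$ and $p=\ell+\ell'$. The two maps
\begin{align*}
y_1(j)&=\big(|j+p|^2-|j+\ell'|^2,\ |j+\ell'|^2-|j|^2\big),\\
y_2(j)&=\big(|j+\ell|^2-|j|^2,\ |j+p|^2-|j+\ell|^2\big)
\end{align*}
are affine and injective. By \eqref{brackets}, all the moments of the complex measure
\[
\sum_j\Theta(j,j+p)\big[c(j,\ell')c(j+\ell',\ell)\,\delta_{y_1(j)}-c(j,\ell)c(j+\ell,\ell')\,\delta_{y_2(j)}\big]
\]
vanish. This measure has an exponential moment, so it is zero. Therefore
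\begin{equation}\label{pair}
\Theta(j,j+p)\,c(j,\ell')c(j+\ell',\ell)=\Theta(j',j'+p)\,c(j',\ell)c(j'+\ell,\ell'),
\end{equation}
where $y_2(j')=y_1(j)$, the right side being zero if $j'\notin\ZZ^2$. Note that $(j'-j)\cdot\ell=\ell\cdot\ell'$.

Suppose that $j$, $p$ and $j+p$ are non-zero. Take $\ell=sq$ and $\ell'=p-sq$, where $q\in\ZZ^2$ is parallel to none of these three vectors and the integer $s$ tends to infinity. The coefficient on the left of \eqref{pair} is a non-zero rational function of $s$. Since $|j'-j|\ge cs$, the right side decays exponentially. Hence $\Theta(j,j+p)=0$, and this holds for every $t$.

It follows that $\mathfrak a$ contains the operator $Z$ which sends $e_j$ to $e_{j+\ell}$ and the other modes to $0$. Then $[Z,\cB_{-\ell}]\in\mathfrak a$, that is,
\[
c(j+\ell,-\ell)\big(\Theta(j+\ell,j+\ell)-\Theta(j,j)\big)=0 .
\]
Taking $\ell=sq$ with $q\wedge j\ne0$ and letting $s\to\infty$ gives $\Theta(j,j)=0$. Thus $\Theta\equiv0$, a contradiction. The derivative is therefore onto, and the inverse function theorem concludes the proof. \qed

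\end{document}
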